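\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\G{{\mathcal G}}
\def\reg{{\rm reg}}
\def\loc{{\rm loc}}
\def\sm{{\rm sm}}
\def\del{\partial}
\def\delbar{\overline{\partial}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Nklt}{Nklt}

\title[Fundamental groups and minimal log canonical centers]{The regional fundamental group of a log canonical singularity is finite modulo its minimal center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Braun's finiteness theorem from klt singularities to all log canonical singularities. Let $W$ be the minimal log canonical center through a point $x$. We show that the regional fundamental group at a general point of $W$ maps onto a normal subgroup of finite index in the regional fundamental group at $x$. In particular, the local fundamental group is finite whenever $x$ itself is not a log canonical center. We also prove the corresponding statement for log canonical Fano pairs. The main step is a local Lefschetz theorem for covers of infinite degree.
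\end{abstract}

\maketitle

\section*{Introduction}

All varieties are complex algebraic. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier. We fix a decomposition $\Delta=\Delta'+\Delta''$ in which $\Delta''\geq 0$ and $\Delta'$ is \emph{standard}:
$$
\Delta'=\sum_P\left(1-\frac1{m_P}\right)P,\qquad m_P\in\ZZ_{\geq1}\cup\{\infty\}.
$$
Let $V\subseteq X$ be a small euclidean ball around $x$. The \emph{regional fundamental group} $\pi_1^\reg(X,\Delta',x)$ is obtained from $\pi_1(V_\sm\setminus\supp\Delta')$ by killing $\gamma^{m_P}$ for all meridians $\gamma$ around divisors $P$ with $m_P<\infty$. The same recipe with $X$ in place of $V$ defines $\pi_1(X_\sm,\Delta')$. The \emph{local fundamental group} is $\pi_1^\loc(X,x):=\pi_1(V\setminus x)$.

Settling a conjecture of Koll\'ar, Braun proved that $\pi_1^\reg(X,\Delta',x)$ is finite if $(X,\Delta)$ is klt, and that $\pi_1(X_\sm,\Delta')$ is finite if in addition $X$ is projective and $-(K_X+\Delta)$ is big and nef~\cite[Thms.~1,~2]{Bra21}. Both groups can be infinite for log canonical (lc) pairs. We show that in this case, up to finite index, the group is already present at a general point of the minimal lc center.

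A \emph{stratum} of an lc pair $(X,\Delta)$ is an lc center or $X$ itself. Among the strata through $x$ there is a smallest one, and it is normal at $x$~\cite[Thm.~9.1]{Fuj11}. It equals $X$ exactly when the pair is klt at $x$.

\begin{introthm}\label{thm:local}
Let $x\in(X,\Delta'+\Delta'')$ be an lc singularity, $W$ the minimal stratum through $x$, and $w\in W$ a general point close to $x$. Then the image $K$ of
$$
\pi_1^\reg(X,\Delta',w)\longrightarrow\pi_1^\reg(X,\Delta',x)
$$
is a normal subgroup of finite index. More precisely, near $x$ there is a klt pair $(W,\Delta_W'+\Delta_W'')$ with a surjection
$$
\pi_1^\reg(W,\Delta_W',x)\longrightarrow\pi_1^\reg(X,\Delta',x)/K.
$$
\end{introthm}

\begin{introthm}\label{thm:global}
Let $(Y,D=D'+D'')$ be a projective lc pair such that $-(K_Y+D)$ is big and nef and its augmented base locus contains no lc center. Then there is a unique minimal stratum $W$. For general $w\in W$, the image of
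$$
\pi_1^\reg(Y,D',w)\longrightarrow\pi_1(Y_\sm,D')
$$
is a normal subgroup of finite index.
\end{introthm}

For a klt pair, $w$ is a smooth point outside the boundary and its group is trivial. So the klt cases of these statements are precisely Braun's two theorems. We do not give a new proof of them: his local theorem enters our argument, applied to $W$.

\subsection*{Fundamental groups of log canonical singularities}
The regional fundamental group of a $d$-dimensional klt singularity has a normal abelian subgroup of rank at most $d$ and of index at most a constant $c(d)$, by Braun, Filipazzi, Moraga, and Svaldi~\cite[Thm.~2]{BFMS}. Log canonical singularities are much wilder. Koll\'ar~\cite{Kol11} found large fundamental groups in dimension three, and Figueroa and Moraga~\cite{FM23} realized all finitely generated free groups in dimension four. Theorem~\ref{thm:local} says that such behaviour can only originate at generic points of lc centers.

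\subsection*{Fundamental groups of projective pairs}
Gachet, Liu, and Moraga~\cite{GLM} described the orbifold fundamental groups of lc Calabi--Yau surfaces and formulated conjectures in higher dimension. For projective pairs with $-(K_Y+D)$ nef, virtual abelianity in the klt case is due to Fu, Guo, Song, and Wang~\cite{FGSW} (for Calabi--Yau varieties) and to Braun and Figueroa~\cite{BF26}. Fu and Song~\cite{FS26} obtain virtual nilpotency in the lc case. We do not use these results. They concern the abstract structure of the group, whereas our theorems say where it is generated, and Theorem~\ref{thm:local} applies also to groups far from nilpotent.

\subsection*{Consequences and limitations}
The first consequence is that Koll\'ar's conjecture holds at every point with positive minimal log discrepancy.

\begin{introcor}\label{cor:loc}
Let $x\in(X,\Delta)$ be an lc singularity, $W$ the minimal stratum through $x$, and $d:=\dim W$. Let $Z\subseteq X$ be a closed algebraic subset of codimension at least two that does not contain $W$. Then $\pi_1(V\setminus Z)$ is finite, and it has a normal abelian subgroup of rank at most $d$ and index at most $c(d)$.

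In particular, if $\dim X\geq2$ and $x$ is not an lc center, then $\pi_1^\loc(X,x)$ is finite. It is cyclic if $d=1$.
\end{introcor}

These bounds do not depend on $\dim X$. For finiteness, even normality is unnecessary.

\begin{introcor}\label{cor:slc}
Let $(X,\Delta)$ be semi-log canonical, and let $Z\subseteq X$ be a closed algebraic subset of codimension at least two containing no slc center. Then $\pi_1(V\setminus Z)$ is finite for a small ball $V$ around any point.
\end{introcor}

\begin{introcor}\label{cor:dlt}
In Theorem~\ref{thm:local} or~\ref{thm:global}, assume that the pair has simple normal crossings at the generic point of $W$, for instance that it is dlt. Then the meridians around the boundary components containing $W$ generate a central subgroup of finite index. In particular, the commutator subgroup is finite.
\end{introcor}

Theorem~\ref{thm:local} has no content when $x$ itself is an lc center, and at such points finiteness does fail, as the cone over an elliptic curve shows. The description of the quotient by $K$ is optimal: if $x_1$ is a klt point and $x_2$ is a zero-dimensional lc center, then for the product singularity $(x_1,x_2)$ this quotient is the regional fundamental group of $x_1$.

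The condition on the augmented base locus in Theorem~\ref{thm:global} cannot be omitted. Take $Y=\PP(\mathcal O\oplus L)$ with $L$ ample on an elliptic curve, let $D$ be the negative section, and put $D'=0$. Then $-(K_Y+D)$ is big and nef and all regional groups are trivial, but $\pi_1(Y)=\ZZ^2$.

\subsection*{The proof of Theorems~\ref{thm:local} and~\ref{thm:global}}
Everything rests on the following Lefschetz theorem. The terminology is explained in Section~\ref{sec:covers}.

\begin{introthm}\label{thm:lef}
Let $x\in(X,\Delta'+\Delta'')$ be an lc singularity, $W$ the minimal stratum through $x$, and $Z\subsetneq W$ a closed algebraic subset. Let $\G$ be the sheaf of sections of a possibly infinite orbifold cover of $(X,\Delta')$ over a neighbourhood $V$ of $x$. Then every section of $\G$ over $(W\setminus Z)\cap V$ agrees near $x$ with a section defined on a full neighbourhood of $x$.
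\end{introthm}

For finite covers, this reflects the uniqueness of minimal lc centers on the covering germ. An infinite cover does not extend to a complex space over $x$, so that argument is unavailable. Nor can we reduce to a Fano pair through a Koll\'ar component, as in~\cite{TX17,Bra21}, since $X$ need not be of klt type.

Instead we solve a $\delbar$-equation on the cover. The use of $L^2$-estimates on covers to prove Lefschetz theorems goes back to Napier and Ramachandran~\cite{NR98}. Summing $L^2$-sections over the sheets is Gromov's method of Poincar\'e series, which is also used in~\cite{Tak00,Bra21}. The observation that makes these tools work locally is that the boundary region of a horn around the non-klt locus has finite volume, provided the horn is not pinched along an lc center. We obtain a holomorphic function on the cover that is close to $1$ on exactly one sheet. The given section is then extended one stratum at a time, using Koll\'ar's sources of lc centers~\cite{Kol13}.

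\subsection*{Structure of the paper}
Part~\ref{part:lef} proves Theorem~\ref{thm:lef}. Sections~\ref{sec:covers} and~\ref{sec:adj} treat orbifold covers and their adjunction, Section~\ref{sec:L2} contains the analysis, and Section~\ref{sec:lef} the induction. Part~\ref{part:fin} deduces the remaining statements.

\part{From the minimal stratum to a neighbourhood}\label{part:lef}

\section{Orbifold covers and their sections}\label{sec:covers}

Let $X$ be normal and $\Delta'$ standard. For a euclidean open set $O\subseteq X$, write $O^\circ:=O_\sm\setminus\supp\Delta'$.

\begin{definition}
An \emph{orbifold cover} of $(X,\Delta')$ over an open set $V$ is a topological covering $p$ of $V^\circ$ with countable, possibly empty, fibers, such that $\gamma^{m_P}$ acts trivially for every meridian $\gamma$ around a divisor $P$ with $m_P<\infty$. Its \emph{sheaf of sections} is the sheaf of sets on $V$ given by
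$$
\G(O):=\{\text{continuous sections of }p\text{ over }O^\circ\}.
$$
We refer to elements of $\G(O)$ as sections of $p$ over $O$.
\end{definition}

Removing a nowhere dense analytic subset from a connected normal space leaves it connected and induces a surjection on fundamental groups. So sections of a covering extend across such subsets. Moreover, a covering given only outside a proper algebraic subset defines an orbifold cover as soon as the condition on meridians holds for all prime divisors $P$. We use both facts without comment.

\begin{lemma}\label{le:sheaf}
The sheaf $\G$ has the following properties.
\begin{enumerate}
\item Two sections over a connected open set that have one germ in common are equal.
\item The stalk $\G_y$ is the set of points of a fiber of $p$ near $y$ that are fixed by $\pi_1^\reg(X,\Delta',y)$.
\item Every subvariety $N\subseteq X$ has a smooth dense Zariski open subset $N^*$, independent of $p$, such that $\G$ is locally constant on $N^*\cap V$.
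\item Let $Z\subseteq A\subseteq X$ be closed algebraic subsets and $V_1\Subset V$ a ball. Any section of $\G$ over $(A\setminus Z)\cap V_1$ extends to a semialgebraic open neighbourhood of this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because $O^\circ$ is connected when $O$ is, and (2) follows from the local conic structure. For (3), take an algebraic Whitney stratification adapted to $N$ and $X\setminus X^\circ$, and use local topological triviality along the piece that is dense in $N$.

For (4), choose a semialgebraic triangulation of $\overline{V_1}$ adapted to $A$, $Z$, $\del V_1$, and $X\setminus X^\circ$. After barycentric subdivision, $A\cap\overline{V_1}$ is a full subcomplex. The open star of an open simplex $s\subseteq V_1$ is conical with respect to each $y\in s$, so $\G(\mathrm{star}\,s)=\G_y$. Thus the section extends to the star of each open simplex in $(A\setminus Z)\cap V_1$. By fullness, a nonempty intersection of two such stars is again such a star, so the extensions glue.
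\end{proof}

We denote by $p_N$ the covering of $N^*\cap V$ given by (3), and we shrink $N^*$ whenever convenient.

\section{Adjunction for orbifold covers}\label{sec:adj}

Let $(X,\Delta)$ be lc, with $X$ affine and $K_X+\Delta\sim_\QQ0$. Choose a dlt modification $g\colon(Y,B_Y)\to(X,\Delta)$; it is projective and crepant, and all its exceptional divisors lie in $\lfloor B_Y\rfloor$~\cite[Thm.~1.34]{Kol13}. The strata of $(X,\Delta)$ are the images of those of $(Y,B_Y)$. For a stratum $S$ of $(Y,B_Y)$, write the Stein factorization of $f:=g|_S$ as
$$
S\xrightarrow{\;h\;}S'\xrightarrow{\;\pi\;}X.
$$
We need two facts from~\cite[Thms.~4.16,~4.19, Cor.~4.42]{Kol13}.
\begin{enumerate}
\item[(S1)] Adjunction gives a dlt pair $(S,B_S)$ with $K_S+B_S\sim_\QQ0$. Its strata are the strata of $(Y,B_Y)$ contained in $S$.
\item[(S2)] If $N$ is a stratum of $(X,\Delta)$, then every irreducible component of $\pi^{-1}(N)$ is the image under $h$ of a stratum of $(S,B_S)$.
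\end{enumerate}
A \emph{source} of a stratum $N$ is a stratum $S$ of $(Y,B_Y)$ that is minimal with $g(S)=N$. The lc centers of a source map to strata strictly contained in $N$.

\begin{lemma}\label{le:adj}
Let $p$ be an orbifold cover of $(X,\Delta')$ over $V$, and let $f\colon S\to N$ be a source of a stratum. Then there is a standard divisor $B_S'\leq B_S$ such that $f^*p_N$ defines an orbifold cover of $(S,B_S')$ over $f^{-1}(V)$.
\end{lemma}

\begin{proof}
Let $B_Y'$ be the coefficientwise maximum of $g_*^{-1}\Delta'$ and $\lfloor B_Y\rfloor$. Then $p$ induces an orbifold cover $q$ of $(Y,B_Y')$, with sheaf of sections $\G_Y$. By Lemma~\ref{le:sheaf}(1), the map $g^{-1}\G\to\G_Y$ is injective. So over a dense Zariski open subset of $S$, the covering $f^*p_N$ is a subcovering of $q_S$, and it suffices to treat $q_S$.

Choose a chain of strata $Y=S_0\supset\dots\supset S_c=S$, each a divisor in the previous one. Near a general point of $S_{i+1}$, the boundary $B_Y$ is a reduced normal crossing divisor and $q$ is given by a $\ZZ^{i+1}$-set. Taking the fixed points of the meridians one after another shows that $q_{S_{i+1}}=(q_{S_i})_{S_{i+1}}$. By induction, we may therefore assume that $S$ is a component of $\lfloor B_Y\rfloor$.

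Let $P\subseteq S$ be a prime divisor with coefficient $b$ in $B_S$. If $b=1$, we give $P$ the coefficient one in $B_S'$, and there is nothing to check. Suppose $b<1$. By~\cite[Prop.~16.6, Cor.~16.7]{Cor92}, near a general point of $P$ there is a smooth cyclic cover of $Y$ of some degree $r$, \'etale outside $P$. On it the preimage $\widetilde S$ of $S$ is smooth, $\widetilde S\to S$ is ramified to order $r$ along $P$, and
$$
b=1-\frac1r+\frac1r\sum_i k_ib_i.
$$
Here the $b_i$ are the coefficients of the other components of $B_Y$ through $P$, and the $k_i\geq1$ are the intersection multiplicities of their preimages with $\widetilde S$.

Nonzero standard coefficients are at least $1/2$. Hence at most one component of $B_Y'-S$ contains $P$, and it has $k_i=1$ and a coefficient $1-1/m$ with $m<\infty$. Put $m=1$ if there is no such component. In suitable coordinates on the cyclic cover, $B_Y'$ becomes $\{y=0\}+(1-1/m)\{z=0\}$. The $r$-th power of a meridian of $P$ in $S$ lifts to a meridian of $\{z=0\}$, so its $rm$-th power acts trivially on $q_S$. Since $1-1/(rm)\leq b$, we can take $1-1/(rm)$ as the coefficient of $P$ in $B_S'$.
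\end{proof}

\section{$L^2$-extension of sections}\label{sec:L2}

\begin{proposition}\label{prop:L2}
Let $f\colon S\to X$ be a projective morphism to an affine variety, $(S,B)$ an lc pair with $K_S+B\sim_\QQ0$, and $B'\leq B$ a standard divisor. Let $x\in Z\subseteq A\subseteq X$, with $Z$ and $A$ closed algebraic subsets. Assume that
\begin{enumerate}
\item $A$ contains $f(\Nklt(S,B))$, but not $f(S)$;
\item no lc center of $(S,B)$ is mapped into $Z$;
\item every connected component of $f^{-1}(x)$ meets $\Nklt(S,B)$.
\end{enumerate}
Let $V$ be a ball around $x$ and $T\subseteq V$ a semialgebraic open neighbourhood of $(A\setminus Z)\cap V$. Let $p$ be an orbifold cover of $(S,B')$ over $f^{-1}(V)$, with a section $\sigma$ over $f^{-1}(T)$.

Then for a smaller ball $V'$ around $x$, there is a section $\tau$ of $p$ over $f^{-1}(V')$ that agrees with $\sigma$ near every point of $\Nklt(S,B)\cap f^{-1}(V'\setminus Z)$.
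\end{proposition}

\begin{proof}
Let $\Omega$ generate $\mathcal O_S(r(K_S+B))$ for some $r>0$, and let $\mu:=|\Omega|^{2/r}$ be the associated measure. It is locally finite exactly at the points outside $\Nklt(S,B)$. Functions on $X$ are pulled back to $S$ without change of notation.

\emph{Step 1: a cutoff function.}
Let $a$ and $b$ be the sums of the squared absolute values of generators of the ideals of $A$ and $Z$. Shrink $V$ so that $a,b<e^{-1}$ on $\overline V$ and so that $\overline V$ lies in the original ball. On the compact semialgebraic set $\overline V\setminus T$, every zero of $a$ is a zero of $b$. By the \L ojasiewicz inequality, $a\geq b^M$ on this set for some $M\geq1$. Thus $V\cap\{a<b^M\}\subseteq T$. Outside $A$, put
$$
\alpha:=-\log(-\log a),\qquad \beta:=-\log(-\log b),\qquad
\chi:=\theta(\beta-\alpha-\log M),
$$
where $\theta\colon\mathbb R\to[0,1]$ is smooth, zero on $(-\infty,1]$, and one on $[2,\infty)$. Then $\chi$ is supported in $T$ and equals one near $A\setminus Z$. The form $\delbar\chi$ is supported in
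$$
R:=V\cap\{a\geq b^{M'}\},\qquad M':=e^2M.
$$
Since $\log a$ is plurisubharmonic, $i\del\delbar\alpha\geq i\del\alpha\wedge\delbar\alpha$, and likewise for $\beta$. Hence there is a constant $C$ with
\begin{equation}\label{eq:curv}
i\del\chi\wedge\delbar\chi\leq C\,i\del\delbar(\alpha+\beta).
\end{equation}
We claim that
\begin{equation}\label{eq:vol}
\int_{f^{-1}(R)}e^{-\alpha-\beta}\,d\mu<\infty.
\end{equation}
For every $\varepsilon>0$, we have on $R\setminus A$
$$
e^{-\alpha-\beta}=|\log a|\,|\log b|\leq M'(\log b)^2
\leq C_\varepsilon\, a^{\varepsilon}\,b^{-(M'+1)\varepsilon}.
$$
Take a log resolution of $(S,B)$ and of the pullbacks of both ideals. Along a divisor of log discrepancy zero, $a$ vanishes by (1), and $b$ does not by (2). The finitely many other relevant divisors have positive log discrepancy. So the right hand side is locally $\mu$-integrable for small $\varepsilon$. As $f$ is proper, \eqref{eq:vol} follows.

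\emph{Step 2: the $\delbar$-equation.}
Let $U$ be the intersection of $f^{-1}(V)$ with a smooth dense affine open subset of $S$ that avoids $\supp B$ and $f^{-1}(A)$. It is Stein, so $\widetilde U:=p^{-1}(U)$ carries a complete K\"ahler metric. Let $\widetilde\chi$ be the smooth function on $\widetilde U$ that equals $\chi$ on the image of $\sigma$ and zero elsewhere.

The form $\Omega$ defines a flat Hermitian metric on $K_{\widetilde U}^{-1}$. We view functions as $K_{\widetilde U}^{-1}$-valued forms of type $(\dim S,0)$; their $L^2$-norm is then the one given by $\mu$. Multiplying the metric by $e^{-\alpha-\beta}$ gives the semipositive curvature form $\Theta=i\del\delbar(\alpha+\beta)$. By the H\"ormander--Demailly theorem~\cite[Thm.~4.1]{Dem82}, a $\delbar$-closed $(0,1)$-form $v$ can be written as $\delbar u$ with
$$
\int|u|^2e^{-\alpha-\beta}d\mu\leq\int|v|^2_\Theta\, e^{-\alpha-\beta}d\mu,
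$$
provided the right hand side is finite. For $v=\delbar\widetilde\chi$, which lives on a single sheet, this is the case by~\eqref{eq:curv} and~\eqref{eq:vol}. Since $e^{-\alpha-\beta}\geq1$, we get a function $u$ such that
\begin{equation}\label{eq:u}
F:=\widetilde\chi-u\ \text{ is holomorphic}\qquad\text{and}\qquad\int_{\widetilde U}|u|^2\,d\mu<\infty.
\end{equation}

\emph{Step 3: boundedness.}
For $s\in U$, put
$$
\Phi(s):=\sum_{p(y)=s}|F(y)|^2,\qquad \Psi(s):=\sum_{p(y)=s}|u(y)|^2.
$$
Then $\Phi\leq2+2\Psi$ and $\Psi\leq2+2\Phi$, and $\Psi$ is $\mu$-integrable. By the mean value inequality, the first series converges locally uniformly, and $\Phi$ is plurisubharmonic. We claim that $\Phi$ is bounded near every point of $f^{-1}(V)$. On a normal space, plurisubharmonic functions extend across analytic sets near which they are bounded above, and across all analytic sets of codimension at least two~\cite{GR56}. So it suffices to consider a general point of a prime divisor $P=\{z=0\}$. There $\mu$ is comparable to $|z|^{-2c}$ times the Lebesgue measure, where $c$ is the coefficient of $P$ in $B$.

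Suppose $c<1$, and let $1-1/m\leq c$ be the coefficient of $P$ in $B'$. After the substitution $z=\zeta^m$, the covering becomes trivial. The measure $\mu$ remains finite and has density comparable to $|\zeta|^{2(m-1-mc)}$, which is bounded below. So the branches of $F$ have summable squared Lebesgue $L^2$-norms. They extend across $\zeta=0$, and $\Phi$ is locally bounded.

Suppose $c=1$. Then a general point of $P$ lies over $A\setminus Z$, so $\chi=1$ near it. Hence $u$ is holomorphic and $\Psi$ is plurisubharmonic there. Apply the mean value inequality on polydiscs of radius $|z|/2$ in the variable $z$ and of fixed radius in the others. It bounds $\Psi$ by a constant multiple of $\int\Psi\,d\mu$. This proves the claim.

\emph{Step 4: an infinite product.}
The function
$$
E(s,t):=\prod_{p(y)=s}\bigl(1-tF(y)^2\bigr)
$$
is holomorphic on $U\times\CC$ and satisfies $|E|\leq e^{|t|\Phi}$. By Step~3 and normality, it extends holomorphically to $f^{-1}(V)\times\CC$.

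Let $s_0\in\Nklt(S,B)$ lie over $V\setminus Z$. Near $s_0$, we have $F=1-u$ on the sheet $\sigma$ and $F=-u$ on all other sheets. As $\Psi$ is bounded there, it follows that
$$
|E(s,t)-(1-t)|^2\leq C_t\,\Psi(s)
$$
for each fixed $t$. The left hand side is therefore continuous and $\mu$-integrable near $s_0$. But every neighbourhood of $s_0$ has infinite measure, so $E(s_0,t)=1-t$. By (2) and continuity, this holds on all of $\Nklt(S,B)\cap f^{-1}(V)$. Since $E(\cdot,t)$ is constant on the connected components of the compact fiber $f^{-1}(x)$, assumption (3) gives
$$
E(s,t)=1-t\qquad\text{for all }s\in f^{-1}(x).
$$

\emph{Step 5: the section.}
By properness and Rouch\'e's theorem, there is a ball $V'$ such that for $s\in f^{-1}(V')$, the function $E(s,\cdot)$ has exactly one zero in $|t|<4$, counted with multiplicity, and none on $|t|=4$. For $s\in U$, its zeros are the numbers $F(y)^{-2}$ with $p(y)=s$ and $F(y)\neq0$. So over $U\cap f^{-1}(V')$, the open set $\{|F|>1/2\}$ meets every fiber of $p$ exactly once. It defines a section $\tau$ over $f^{-1}(V')$.

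On a small connected neighbourhood of a point $s_0$ as in Step~4 lying over $V'$, the sheets $\sigma$ and $\tau$ are equal or disjoint. If they were disjoint, then $|u|=|F|>1/2$ on the sheet $\tau$, which has infinite measure. This contradicts~\eqref{eq:u}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lef}}\label{sec:lef}

We use induction on the codimension of $W$. If $W=X$, the statement only says that sections extend across $Z$. If $x\notin Z$, there is nothing to prove. So let $W\neq X$ and $x\in Z$.

Shrink $X$ so that it is affine, $K_X+\Delta\sim_\QQ0$, and all strata contain $x$. Then they all contain $W$. List them by nondecreasing dimension as $W=N_0,N_1,\dots,N_k=X$. We show successively for $j=1,\dots,k$ that, after shrinking $V$, the given section $\sigma$ extends to $((N_0\cup\dots\cup N_j)\setminus Z)\cap V$. For $j=k$, we get a section over $V\setminus Z$ and hence over $V$, as required.

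Fix $j$, and put $A:=N_0\cup\dots\cup N_{j-1}$ and $N:=N_j$. By Lemma~\ref{le:sheaf}(4), we may assume that $\sigma$ is defined on a semialgebraic open neighbourhood $T$ of $(A\setminus Z)\cap V$. Let $f=\pi\circ h\colon S\to N$ be a source. Choose $N^*$ disjoint from $A$ and such that $\pi$ is \'etale over it.

\emph{Extension on the source.}
Let $p$ be the given cover. By Lemma~\ref{le:adj}, $f^*p_N$ is an orbifold cover of $(S,B_S')$, and it has the section $f^*\sigma$ over $f^{-1}(T)$. Every lc center of $(S,B_S)$ maps onto a stratum strictly inside $N$. This stratum lies in $A$, and it does not lie in $Z$ because it contains $W$. Moreover, (S2) and $N\not\subseteq A$ show that
\begin{equation}\label{eq:meet}
\text{for $y\in A\cap N$, each connected component of $f^{-1}(y)$ meets $\Nklt(S,B_S)$.}
\end{equation}
So Proposition~\ref{prop:L2} applies and, after shrinking $V$, yields a section $\tau$ of $f^*p_N$ over $f^{-1}(V)$. By~\eqref{eq:meet}, Lemma~\ref{le:sheaf}(1), and properness of $f$,
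\begin{equation}\label{eq:agree}
\tau=f^*\sigma\quad\text{over a neighbourhood of }(A\setminus Z)\cap V.
\end{equation}

\emph{Descent to $N^*$.}
Over $N^*\cap V$, the section $\tau$ is constant on the connected fibers of $h$, so it is a section of $\pi^*p_N$. The set of $y\in N^*\cap V$ for which it takes a single value on $\pi^{-1}(y)$ is open and closed. We show that this set meets every connected component $C$ of $N^*\cap V$.

For small $V$, each connected component of $\pi^{-1}(V)$ contains a point over $x$. Let $C'$ be one whose image meets $C$. By (S2) and minimality of $W$, every irreducible component of $\pi^{-1}(W)$ maps onto $W$. Hence $C'$ contains a point over some $y\in W\setminus Z$. As $S'$ is normal, $C'\cap\pi^{-1}(N^*)$ is connected and dense in $C'$. Thus $y$ lies in the closure of $C$, and~\eqref{eq:agree} shows that $\tau$ is single valued over the points of $C$ near $y$. Therefore $\tau$ descends to a section $\sigma_N$ of $\G$ over $N^*\cap V$.

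\emph{Extension over $N\setminus A$.}
At every point of $N\setminus A$, the minimal stratum is $N$, which has smaller codimension than $W$. By the induction hypothesis, $\sigma_N$ extends to a germ of $\G$ at each point of $(N\setminus A)\cap V$. These germs are unique by Lemma~\ref{le:sheaf}(1), so they form a section over $(N\setminus A)\cap V$. By~\eqref{eq:agree} and the same uniqueness, this section agrees with $\sigma$ near $A\setminus Z$. The two glue to a section over $((A\cup N)\setminus Z)\cap V$. \qed

\part{Finiteness}\label{part:fin}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We may assume $W\neq\{x\}$. Shrink $X$ as in Section~\ref{sec:lef}; then $W$ is normal and affine. Let $V$ be a small ball around $x$ and $\Gamma:=\pi_1^\reg(X,\Delta',x)$. The set $W^*\cap V$ is connected, and we take for $w$ any of its points.

\begin{lemma}\label{le:normal}
The subgroup $K$ is normal in $\Gamma$, and monodromy along $W^*$ defines a surjection $\rho\colon\pi_1(W^*\cap V,w)\to\Gamma/K$.
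\end{lemma}

\begin{proof}
Orbifold covers over $V$ correspond to countable $\Gamma$-sets $\Sigma$. Their sheaves of sections have stalks $\G_x=\Sigma^\Gamma$ and $\G_w=\Sigma^K=\mathrm{Hom}_\Gamma(\Gamma/K,\Sigma)$. The monodromy action of $\pi_1(W^*\cap V,w)$ on $\G_w$ is natural in $\Sigma$. By Yoneda's lemma, it is given by a homomorphism
$$
\rho\colon\pi_1(W^*\cap V,w)\longrightarrow N_\Gamma(K)/K.
$$
Write $H/K$ for its image. The sections of $\G$ over $W^*\cap V$ then form the set $\Sigma^H$. Theorem~\ref{thm:lef} with $Z=W\setminus W^*$ gives $\Sigma^H=\Sigma^\Gamma$. For $\Sigma=\Gamma/H$, this forces $H=\Gamma$.
\end{proof}

Now let $p$ be the orbifold cover given by $Q:=\Gamma/K$. Then $p_W$ is the Galois covering with group $Q$ defined by $\rho$. It remains to bound its ramification by a klt boundary on $W$.

Let $f=\pi\circ h\colon S\to W$ be a source. As $W$ is minimal, $(S,B_S)$ is klt. Let $\Lambda_0\geq0$ be the discriminant of $h$. Its coefficient at a prime divisor $P'\subseteq S'$ is one minus the log canonical threshold of $h^*P'$ with respect to $(S,B_S)$, taken over the generic point of $P'$. By the canonical bundle formula~\cite{Amb04}, on a sufficiently high resolution of $S'$ the discriminant is sub-klt and the moduli part is nef over $S'$. The moduli part is also big over $S'$, since the resolution is birational. As $S'$ is affine, it is $\QQ$-linearly equivalent to effective divisors with arbitrarily small multiplicities. Pushing one of these forward, we get
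$$
\Lambda\geq\Lambda_0\quad\text{with}\quad(S',\Lambda)\text{ klt}\quad\text{and}\quad K_{S'}+\Lambda\sim_\QQ0.
$$

Following Fujino and Gongyo~\cite[Lem.~1.1]{FG12}, we descend this pair to $W$. Let $R_\pi$ be the ramification divisor of $\pi\colon S'\to W$, and put
$$
\Delta_W:=\frac1{\deg\pi}\,\pi_*(\Lambda+R_\pi).
$$
Then $K_W+\Delta_W\sim_\QQ0$. On a Galois closure of $\pi$, the crepant pullback of $(W,\Delta_W)$ is the average of the conjugates of the crepant pullback of $(S',\Lambda)$. These conjugates are sub-klt, so $(W,\Delta_W)$ is klt.

Let $P\subseteq W\setminus W^*$ be a prime divisor. Let $P_i\subseteq S'$ be the prime divisors over $P$, with ramification indices $e_i$ and coefficients $\lambda_i$ in $\Lambda$. The coefficient of $P$ in $\Delta_W$ is a weighted average of the numbers $1-(1-\lambda_i)/e_i$. For each $i$, choose a prime divisor of $S$ dominating $P_i$. Let $a_i$ be its multiplicity in $h^*P_i$, and let $1-1/m_i$ be its coefficient in the divisor $B_S'\leq B_S$ of Lemma~\ref{le:adj}. Here $m_i<\infty$ because $(S,B_S)$ is klt. The definition of the discriminant gives
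$$
1-\lambda_i\leq\frac1{a_im_i}.
$$
A meridian of the chosen divisor maps to the $e_ia_i$-th power of a meridian $\gamma$ of $P$, and this applies to every branch of $P$ in $V$. By Lemma~\ref{le:adj}, we have $\rho(\gamma)^{e_ia_im_i}=1$. So with $n_P:=\gcd_i(e_ia_im_i)$, we get
$$
\rho(\gamma)^{n_P}=1\qquad\text{and}\qquad 1-\frac1{n_P}\leq1-\frac{1-\lambda_i}{e_i}\quad\text{for all }i.
$$
Thus $\Delta_W':=\sum_P(1-1/n_P)P$ is standard with $\Delta_W'\leq\Delta_W$, and $\rho$ factors through $\pi_1^\reg(W,\Delta_W',x)$. This group is finite by~\cite[Thm.~1]{Bra21}, and so is $Q$. \qed

\section{Proofs of Theorem~\ref{thm:global} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By assumption, $-(K_Y+D)\sim_\QQ H+E$ with $H$ ample and $E\geq0$ containing no lc center. For small $\varepsilon>0$, the pair $(Y,D+\varepsilon E)$ is lc with the same strata, and $-(K_Y+D+\varepsilon E)$ is ample. Adding $\varepsilon E$ to $D''$, we may assume that $L:=-r(K_Y+D)$ is very ample for some $r>0$.

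Let $x\in(X,\Delta'+\Delta'')$ be the vertex of the normal affine cone over $(Y,D'+D'')$ with respect to $L$. This pair is lc~\cite[Lem.~3.1]{Kol13}. On the total space of $L^{-1}$, its crepant boundary is the preimage of $D$ plus $1-1/r$ times the zero section. So its strata are exactly the cones over the strata of $(Y,D)$. They all contain $x$, and hence $(Y,D)$ has a unique minimal stratum $W$.

The $\CC^*$-bundle $X\setminus x\to Y$ induces a surjection $\pi_1^\reg(X,\Delta',x)\to\pi_1(Y_\sm,D')$. It also identifies the regional fundamental group at a point of $X\setminus x$ with the one at its image. So the claim follows from Theorem~\ref{thm:local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loc}]
Apply Theorem~\ref{thm:local} with $\Delta'=0$ and $w\notin Z$. By normality, $\pi_1(V_\sm)=\pi_1(V_\sm\setminus Z)$ surjects onto $\pi_1(V\setminus Z)$. This kills $K$, because $w$ has a contractible neighbourhood in $V\setminus Z$. Hence $\pi_1(V\setminus Z)$ is a quotient of $\pi_1^\reg(W,\Delta_W',x)$. The latter is finite, and it is cyclic if $d=1$.

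The bounds follow from~\cite[Thm.~2]{BFMS}, which is stated for the largest standard divisor below the boundary. We may assume that this is $\Delta_W'$: as $W$ is affine, we can replace $\Delta_W''$ by $1/k$ times a general member of $|k\Delta_W''|$ for large and divisible $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slc}]
We may assume that $X$ is affine and that $V$ is centered at $x\in Z$. There is a smallest slc stratum $W$ through $x$, and it is normal at $x$~\cite{Fuj14}. Let $\nu\colon\overline X\to X$ be the normalization, with its induced lc boundary, and let $C$ be the normalized conductor, with its different. Then $X$ is obtained from $\overline X$ by gluing along an involution $\iota$ of $C$ that preserves the different~\cite[Sec.~5.1]{Kol13}.

By (S1) and (S2), the minimal stratum through a point of $C$ maps onto the minimal stratum through its image in $\overline X$. So the dimension of the minimal stratum is constant on the fibers of $\nu$. Consequently, for each $\overline x\in\nu^{-1}(x)$, the minimal stratum $\overline W$ through $\overline x$ maps onto $W$.

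Consider a covering of $V\setminus Z$ with a section over $(W\setminus Z)\cap V$. By Theorem~\ref{thm:lef}, its pullback to $\overline X\setminus\nu^{-1}(Z)$ has a section near each $\overline x$ that extends the given one along $\overline W$. Near each point of $C$ over $x$, these sections are compatible with $\iota$, since they are so along the minimal stratum. They therefore descend to $X$. Applied to the covering defined by the image of $\pi_1((W\setminus Z)\cap V)$, this shows that
$$
\pi_1((W\setminus Z)\cap V)\longrightarrow\pi_1(V\setminus Z)
$$
is surjective. As $\overline W\to W$ is finite and surjective, the loops that lift to loops in $\overline W$ near $\overline x$ form a subgroup of finite index on the left. Its image is finite by Corollary~\ref{cor:loc}, applied to $\overline x\in\overline X$ and $\nu^{-1}(Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dlt}]
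By the cone construction, it suffices to treat the local case. The meridians in question generate $K$. Along $W^*$, the complement of the boundary in a tubular neighbourhood is homotopy equivalent to a principal torus bundle, so the meridians are central in its fundamental group. By Lemma~\ref{le:normal}, $\Gamma$ is generated by $K$ and by lifts of loops in $W^*\cap V$ to this bundle. Hence $K$ is central. It has finite index by Theorem~\ref{thm:local}, so the commutator subgroup is finite by Schur's theorem.
\end{proof}

\end{document}
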